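\documentclass[runningheads,11pt]{llncs}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathtools, amssymb}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\DDD{\mathcal D}
\def\OOO{\mathcal O}
\def\UUU{\mathcal U}
\def\EE{\mathop{\mathbf E}}
\def\cut{\operatorname{cut}}
\def\trim{\operatorname{trim}}
\usepackage[colorlinks]{hyperref}

\begin{document}

\title{Semirandom Planted Clique Below $\sqrt n$:\\ Optimal Lists down to $n^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Semirandom Planted Clique Below $\sqrt n$}
\institute{}
\maketitle

\begin{abstract}
We show that a planted clique of size $k \ge \tilde\Omega(n^{1/3})$ can be list-decoded in the semirandom model of Feige and Kilian, with a list of only $\OOO(n^2/k^2)$ cliques. Earlier work obtains lists of polynomial size only for $k \ge \Omega(\sqrt{n \log n})$, and $\sqrt n$ has been regarded as the information-theoretic threshold of the model. Our list size is optimal up to a constant factor throughout the range $\tilde\Omega(n^{1/3}) \le k \le \sqrt n$. The algorithm runs in time $n^{\OOO(\log n)}$, and its main step, which prunes any list to this size, runs in polynomial time. Under the planted clique hypothesis, polynomial-size list decoding therefore has a statistical vs.\ computational gap even in the semirandom model. We also show that polynomial lists do not exist when $(\log n)^2 \le k \le n^{o(1)}$.

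\smallskip

The proof rests on a counting theorem. If $N$ isolated, nearly disjoint cliques cover most of each other's edges a large constant number of times, then they can essentially be described with $\OOO((\log n)^5)$ bits per clique. A long list of candidates thus yields a short description of many edges leaving one candidate, and that candidate cannot be the planted one.
\end{abstract}

\section{Introduction}

Before asking how fast a hidden structure can be found, one should ask whether the data determine it. For a $k$-clique planted in a uniformly random graph on $n$ vertices, the two questions appear to have very different answers. The clique is determined once $k$ exceeds roughly $2 \log n$, but the known polynomial-time algorithms need $k \ge \Omega(\sqrt n)$ \cite{AKS98}. The planted clique hypothesis says that none exists for $k \le n^{1/2 - \delta}$, for any constant $\delta > 0$.

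Feige and Kilian \cite{FK01} proposed a \emph{semirandom} model in which only the pairs touching the clique are random. A uniformly random $k$-subset $S$ of $V = [n]$ is chosen, and a set $R$ is formed by keeping each pair in $\cut(S) \coloneqq S \times (V \setminus S)$ independently with probability $1/2$. An adversary sees $S$ and $R$. It then outputs any graph $G$ in which $S$ is a clique and every edge in $\cut(S)$ belongs to $R$. In particular, it may delete cut edges and it controls $G[V \setminus S]$ completely. Since it can add decoy cliques, the goal is to output, given $G$ and $k$, a short list that contains $S$.

Steinhardt \cite{Ste17} studied the statistical limits of this model. He showed that one random vertex of $S$ identifies $S$ when $k \gg \sqrt{n \log n}$. When $k \ll \sqrt n$ it does not, and lists of size $\OOO(n/k)$ fail. Since $\sqrt n$ is also the conjectured computational threshold, he asked whether robustness makes the statistical vs.\ computational gap disappear.

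Efficient algorithms have since approached $\sqrt n$ from above. Semidefinite programs reached $k \approx n^{2/3}$ \cite{CSV17,MMT20}, and Buhai, Kothari, and Steurer \cite{BKS23} reached $n^{1/2 + \delta}$ in time $n^{\OOO(1/\delta)}$. For an adversary that does not delete cut edges, B{\l}asiok, Buhai, Kothari, and Steurer \cite{BBKS24} reached $\sqrt n (\log n)^2$. Guruswami and Wang \cite{GW25} lowered this to $\sqrt{n \log n}$, which they describe as the believed threshold for outputting a list of polynomial size.

Much less is known below $\sqrt n$, even with unlimited time. The existing bounds on list size \cite{Ste17,BKS23} use the fact that nearly disjoint $k$-sets soon run out of vertices. This is false for $k \le \sqrt n$, where superpolynomially many $k$-sets can have pairwise intersections $\OOO(\log n)$. For $k = n^{0.49}$, we know of no previous bound better than the brute-force $n^{\OOO(\log n)}$.

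We determine the list size all the way down to the cube root.

\begin{theorem} [main] \label{thm:main}
There is a constant $\alpha$ such that the following hold for $k \ge \alpha n^{1/3} (\log n)^{7/3}$, against every adversary, with probability $1 - \OOO(1/n)$.
\begin{itemize}
\item A deterministic $n^{\OOO(\log n)}$-time algorithm outputs a list of $\OOO(n^2/k^2)$ cliques that contains $S$.
\item Any list that contains $S$ can be pruned to such a list in time polynomial in $n$ and the length of the list.
\end{itemize}
\end{theorem}

The fully random model is a special case of the semirandom one. So for $n^{1/3 + \delta} \le k \le n^{1/2 - \delta}$, a polynomial list exists but, under the planted clique hypothesis, cannot be found in polynomial time. In this sense robustness does not remove the gap. The threshold in Steinhardt's formulation also turns out to depend on the advice being a single vertex.

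\begin{corollary} \label{cor:four}
For $k \ge \alpha n^{1/3} (\log n)^{7/3}$, the graph $G$ and four random vertices of $S$ determine $S$ exactly, in time $n^{\OOO(\log n)}$, with probability $1 - o(1)$.
\end{corollary}

Our second theorem shows that the list size in Theorem~\ref{thm:main} is optimal, and that a polynomial lower bound on $k$ cannot be avoided.

\begin{theorem} [lower bounds] \label{thm:lower}
Let $k \ge (\log n)^2$. Consider an algorithm, of any running time, whose list contains $S$ with probability at least $1/2$ against every adversary.
\begin{itemize}
\item[(a)] If $k \le \sqrt n$, its list size is $\Omega(n^2/k^2)$.
\item[(b)] If $k (2000k)^r \le n$ for an integer $r \ge 1$, its list size is $\Omega(k^{(r^2 + r - 1)/2})$. For $k = n^{o(1)}$, this gives $n^{(1/2 - o(1)) \log n / \log k}$.
\end{itemize}
\end{theorem}

Taking $r = 4$ shows that $n^2/k^2$ is no longer the right answer at $k \approx n^{1/5}$. We leave open whether polynomial lists exist for every $k = n^{\Omega(1)}$. We also do not settle whether polynomial time is possible at $k = \OOO(\sqrt n)$. Theorem~\ref{thm:main} holds with or without deletions, whereas the adversaries in Theorem~\ref{thm:lower} use them.

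The idea behind Theorem~\ref{thm:main} is to count pairs in place of vertices. Here is an outline that ignores logarithmic factors.
\begin{itemize} \itemsep=0.5ex
\item A list of $N$ cliques with $N$ a large multiple of $n^2/k^2$ runs out of \emph{pairs}. Most pairs inside a typical clique then lie in many other cliques. We call such a family a \emph{web}.
\item Writing down $N$ arbitrary cliques takes about $Nk$ bits. We prove that a web takes only about $N$ bits.
\item A suitable web covers about $Nk^2$ pairs, and about $Nk^3/n$ of them lie in the cut of one of its members $T$.
\item If $k^3 \gg n$, we have named far more edges of $\cut(T)$ than we have spent bits. A random cut does not allow this, so $T$ can be deleted.
\end{itemize}

The second step is the core of the paper. Its basic tool is a $1$-norm covering bound for sums of indicator vectors. We prove that bound by random sampling, in the manner of Maurey's empirical method as used for restricted isometries by Rudelson and Vershynin \cite{RV08}. Counting objects through small fingerprints is the idea behind the container method \cite{KW82,BMS18}, and our repeated correction of errors resembles the decoding of expander codes \cite{SS96}.

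\paragraph{Organization.}

Section~\ref{sec:clean} recalls the known tests on a list of candidates. Section~\ref{sec:web} reduces pruning to a statement about counting webs. Section~\ref{sec:1norm} proves the covering bound and uses it to encode the cliques through one vertex. Section~\ref{sec:count} counts webs, and Section~\ref{sec:wrap} completes the proof of Theorem~\ref{thm:main}. The lower bounds are in Appendix~\ref{app:lower}.

\section{Check Intersections} \label{sec:clean}

Throughout, $\log$ is to base $2$ and $n$ is sufficiently large. Until the appendix, $k$ is as in Theorem~\ref{thm:main}. Put $\ell \coloneqq \lceil 3 \log n \rceil$.

A $k$-clique $T$ is \emph{isolated} if every vertex outside $T$ has at most $0.6k$ neighbors in $T$. A list of distinct $k$-cliques is \emph{clean} if all of them are isolated and any two share at most $\ell$ vertices. The following facts are standard \cite{Ste17,BKS23}.

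\begin{lemma} \label{lem:clean}
With probability $1 - \OOO(1/n)$ over $R$, for every choice of the adversary,
\begin{itemize}
\item[(a)] $S$ is isolated;
\item[(b)] every other $k$-clique shares at most $\ell$ vertices with $S$;
\item[(c)] $S$ consists of some $\ell$ vertices together with all their common neighbors.
\end{itemize}
\end{lemma}

\begin{proof}
By Hoeffding's inequality, (a) fails with probability at most $n e^{-0.02k}$. Given (a), a $k$-clique $T \ne S$ has at least $0.4k \ge \ell$ vertices outside $S$. A violation of (b) therefore puts an $\ell \times \ell$ biclique in $R$, which has probability at most $n^{2\ell} 2^{-\ell^2} \le n^{-\ell}$. For (c), the first $\ell$ vertices of $S$ have a common neighbor outside $S$ with probability at most $n 2^{-\ell}$. \qed
\end{proof}

So we can make any list clean without losing $S$. First discard duplicates and all sets that are not isolated $k$-cliques. Then discard \emph{both} members of every pair that shares more than $\ell$ vertices.

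\section{The Reduction to Counting Webs} \label{sec:web}

In this section we define webs and state the counting theorem. We then show that it lets us delete a clique from any long clean list.

\subsection{Webs}

Let $K \ge 2$ be the absolute constant fixed in Section~\ref{sec:1norm}.

\begin{definition}
A \emph{web} of size $N \ge 1$ in a graph is a clean list $T_1, \dotsc, T_N$ together with nonempty \emph{cores} $C_i \subset T_i$ such that every $v \in C_i$ has at least $0.9k$ \emph{partners} in $C_i$. Here a partner of $v$ is a vertex $u \ne v$ such that at least $K$ cores contain both $u$ and $v$. A pair of vertices is \emph{covered} if some core contains it.
\end{definition}

\begin{lemma} \label{lem:size}
In a web of size $N$, the union of the cores has at most $2N\ell$ vertices, and $N \ge 0.8 k^2/\ell^2$.
\end{lemma}

\begin{proof}
Let $v \in C_i$. Each of its partners in $C_i$ lies in another core through $v$, and each such core contains at most $\ell$ of them. So $v$ lies in at least $0.9k/\ell$ cores. As $\sum_i |C_i| \le Nk$, the first claim follows. Similarly, $C_1$ contains at least $(0.9k)^2$ ordered pairs of partners. Each lies in another core, and each other core contains at most $\ell^2$ of them. \qed
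\end{proof}

In Section~\ref{sec:count} we prove the following statement, with $\lambda \coloneqq \beta (\log n)^5$ for an absolute constant $\beta \ge 1$.
\begin{quote}
$(\diamondsuit)$ For each $1 \le N \le n^2$, there is a collection $\DDD_N$ of at most $2^{\lambda N/2}$ tuples $(B_1, \dotsc, B_N)$ of subsets of $V$, depending only on $n$, $k$, and $N$, with this property. For every graph on $V$ and every web of size $N$ in it, some tuple in $\DDD_N$ satisfies $C_i \subset B_i \subset T_i$ for all $i$.
\end{quote}
This statement involves no randomness. The random cut enters through a union bound.

\begin{proposition} \label{pro:safe}
Assume $(\diamondsuit)$. With probability $1 - \OOO(1/n)$ over $R$, for every choice of the adversary, every web of size $N \le n^2$ in $G$ covers fewer than $\lambda N$ pairs of $\cut(S)$.
\end{proposition}

\begin{proof}
Fix $S$. For $B \in \DDD_N$, let $F_B$ be the set of pairs of $\cut(S)$ that lie inside some $B_i$. This set does not depend on $R$. So the probability that some $N$ and $B$ have $|F_B| \ge \lambda N$ and $F_B \subset R$ is at most $\sum_{N \ge 1} 2^{\lambda N/2 - \lambda N} = \OOO(1/n)$.

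Suppose this does not happen. Given a web, take $B$ from $(\diamondsuit)$. Every $B_i$ is a clique of $G$, so $F_B \subset R$, and hence $|F_B| < \lambda N$. The set $F_B$ contains all covered pairs of $\cut(S)$. \qed
\end{proof}

\subsection{Finding a Clique to Delete}

We obtain webs by peeling.

\begin{lemma} \label{lem:peel}
Let $T_1, \dotsc, T_M$ be a clean list. Let $C_i \subset T_i$ be sets of size at least $s$ that together contain at most $h$ distinct pairs. Let $\gamma > 0$ satisfy
\[ s - \gamma k \ge 0.92k \qquad\text{and}\qquad 100Kh < \gamma k^2 M. \]
Then we can find in polynomial time a web on some of the $T_i$ whose cores have size at least $s - \gamma k$.
\end{lemma}

\begin{proof}
Call a pair \emph{light} if fewer than $K$ of the current sets contain it. While some $v \in C_i$ forms light pairs with at least $k/100$ other vertices of $C_i$, remove $v$ from $C_i$. Discard a set as soon as it has lost at least $\gamma k$ vertices.

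Charge each removal to the light pairs that caused it. A charge lowers the number of sets containing the pair, so each pair is charged fewer than $K$ times. There are thus at most $100Kh/k < \gamma k M$ removals, and some set survives. Each vertex of a surviving set has at least $0.92k - 1 - 0.01k \ge 0.9k$ partners in it. \qed
\end{proof}

The resulting web may cover too few pairs to be useful, because it may cover each of them very often. In that case it contains a web of at most half the size, and we try again.

\begin{proposition} \label{pro:find}
Let $N_0 \coloneqq \lceil 1300 K n^2/k^2 \rceil$. Given a clean list of $N_0$ cliques, we can find in polynomial time a web of some size $N \le N_0$ and a clique $T$ on the list such that the web covers at least $\lambda N$ pairs of $\cut(T)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:peel} with $C_i = T_i$, $h = n^2/2$, and $\gamma = 0.04$. This gives a web whose cores have size at least $0.96k$. Put $\eta \coloneqq 1/(100 \log n)$ and repeat the following round.

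Let the current web have size $N$, and put $\Delta \coloneqq \lambda N/(\eta k)$. Lemma~\ref{lem:size} gives $N \ge 2$ and $\Delta \ge k$. Call a vertex \emph{popular} if it lies in at least $2\Delta$ covered pairs. There are two cases.
\begin{itemize} \itemsep=0.5ex
\item Some $T_i$ contains at least $\eta k$ popular vertices. Each of them lies in at least $2\Delta - k \ge \Delta$ covered pairs of $\cut(T_i)$. That makes at least $\eta k \Delta = \lambda N$ pairs, and we stop.
\item Every $T_i$ contains fewer than $\eta k$ popular vertices. Remove the popular vertices from all cores, and keep any $M = \lfloor N/2 \rfloor \ge N/3$ of the resulting sets. They contain at most $h = n\Delta$ pairs. Apply Lemma~\ref{lem:peel} with $\gamma = \eta$ to get the next web.
\end{itemize}
In the second case, the condition $100Kh < \gamma k^2 M$ follows from
\[ k^3 > 300 K n \lambda/\eta^2 = \Theta\bigl(n (\log n)^7\bigr), \]
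which holds when $\alpha$ is large. Each round shrinks the cores by at most $2\eta k$. So the condition $s - \gamma k \ge 0.92k$ holds in each of the first $\lfloor 2 \log n \rfloor$ rounds. If none of these rounds stopped, we would have a web of size less than $2N_0/n^2 < 1$, which is impossible. \qed
\end{proof}

\section{Fingerprints and a 1-norm Covering Bound} \label{sec:1norm}

To prove $(\diamondsuit)$ we will describe a web one vertex at a time. Suppose that the cliques are already known on a set $U$, and that a new vertex lies in $d$ cores. Naming them directly costs about $d \log N$ bits. This section saves a factor that is almost the size of a clique's trace on $U$.

Fix $N \le n^2$, a real $\kappa > 0$, and sets $A_1, \dotsc, A_N \subset U$ with
\begin{equation} \label{eq:sets}
|A_i| \le \kappa \qquad\text{and}\qquad |A_i \cap A_j| \le \ell \quad (i \ne j).
\end{equation}
For $a \subset [N]$, let $f_a \coloneqq \sum_{i \in a} 1_{A_i}$. For a function $g$ on $U$ and a set $E \subset U$, write
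\[
\|g\|_E^2 \coloneqq \sum_{u \in E} g(u)^2
\qquad\text{and}\qquad
\|g\|_{1,L} \coloneqq \sum_{u :\, |g(u)| \ge L} |g(u)|.
\]
The latter is the $1$-norm of the large entries of $g$. We fix the constants
\[
\varepsilon \coloneqq 10^{-3}, \qquad
\tau_0 \coloneqq (202/\varepsilon)^4, \qquad
L \coloneqq 4\tau_0/\varepsilon, \qquad
K \coloneqq 1000L.
\]

\subsection{The Covering Bound}

\begin{lemma} \label{lem:cover}
There is $\Lambda = \OOO((\log n)^4)$, depending only on $n$, such that the following holds for every real $\rho > 0$. The subsets of $[N]$ of size at most $\rho$ can be partitioned into at most $2^{\Lambda\rho/\kappa}$ classes so that any $a, a'$ in the same class satisfy
\[ \|f_a - f_{a'}\|_{1,L} \le \varepsilon \kappa \rho. \]
\end{lemma}

\begin{proof}
Put $t \coloneqq \ln(8n^2)$, $\theta \coloneqq 2t\ell/\kappa$, and $\Lambda \coloneqq 8 t \ell \log n \cdot \log(n^2 + 1)$. If $\theta \ge 1$, use singleton classes, of which there are at most $(N+1)^{\theta\rho} \le 2^{\Lambda\rho/\kappa}$. So assume $\theta < 1$.

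We refine a partition in steps. A parameter $\tau$ is halved at each step, and each class carries a set $E \subset U$ such that
\begin{equation} \label{eq:inv}
\|f_a\|_E^2 \le \tau \kappa \rho \qquad\text{for all $a$ in the class.}
\end{equation}
We start with one class, $E = U$, and $\tau = n^2$. Then \eqref{eq:inv} holds because $f_a \le N$ and $\|f_a\|_1 \le \kappa\rho$. While $\tau \ge \tau_0$, we treat each class as follows.

\emph{Take fingerprints.} Let $\Gamma_{ij} \coloneqq |A_i \cap A_j \cap E|$ for $i \ne j$, and let $\Gamma_{ii} \coloneqq 0$. For $a$ in the class, put $\mu \coloneqq \Gamma 1_a$. Form $Y \subset a$ by keeping each element independently with probability $\theta$, and put $\hat\mu \coloneqq \Gamma 1_Y/\theta$. The entry $\hat\mu_i$ has mean $\mu_i$ and is a sum of independent terms in $[0, \kappa/(2t)]$. Its variance is thus at most $\mu_i \kappa/(2t)$. By Bernstein's inequality,
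\begin{equation} \label{eq:bern}
|\hat\mu_i - \mu_i| \le \sqrt{\kappa\mu_i} + \kappa/3
\end{equation}
except with probability $2e^{-t}$. So \eqref{eq:bern} holds for all $i$ with probability at least $3/4$. Also $|Y| \le 2\theta\rho$ with probability at least $1/2$. Fix a $Y$ with both properties and call it the \emph{fingerprint} of $a$. Split the class by fingerprint into at most $(N+1)^{2\theta\rho}$ parts.

\emph{Compare members of one part.} By considering $\mu_i \ge \kappa$ and $\mu_i < \kappa$ separately, \eqref{eq:bern} gives $|\sqrt{\hat\mu_i} - \sqrt{\mu_i}| \le \frac43 \sqrt\kappa$. Let $a'$ have the same fingerprint as $a$, and put $\mu' \coloneqq \Gamma 1_{a'}$. Then $|\sqrt{\mu_i} - \sqrt{\mu'_i}| \le 3\sqrt\kappa$, and so
\[ |\mu_i - \mu'_i| \le 6 \sqrt{\kappa \min(\mu_i, \mu'_i)} + 9\kappa. \]
By \eqref{eq:inv}, $\sum_{i \in a} \mu_i \le \|f_a\|_E^2 \le \tau\kappa\rho$. Cauchy--Schwarz then gives $\sum_{i \in a} \sqrt{\kappa\mu_i} \le \sqrt\tau \kappa\rho$, and likewise for $a'$ and $\mu'$. Therefore
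\begin{align}
\|f_a - f_{a'}\|_E^2
&= \sum_{i \in a \triangle a'} |A_i \cap E| + \langle 1_a - 1_{a'}, \mu - \mu' \rangle \notag \\
&\le (2 + 12\sqrt\tau + 18) \kappa\rho \le 32 \sqrt\tau \kappa\rho. \label{eq:close}
\end{align}

\emph{Set aside the large entries.} In each part, pick a member $a_0$ and put $H \coloneqq \{u \in E : f_{a_0}(u) \ge \tau/8\}$. Then $|H| \le 8\kappa\rho/\tau$. By \eqref{eq:close} and Cauchy--Schwarz, any $a, a'$ in the part satisfy
\begin{equation} \label{eq:aside}
\sum_{u \in H} |f_a(u) - f_{a'}(u)| \le 16 \tau^{-1/4} \kappa\rho.
\end{equation}
On the remaining points, since $\tau \ge 2^{16}$,
\[
\|f_a\|_{E \setminus H}^2
\le 2 \|f_{a_0}\|_{E \setminus H}^2 + 2 \|f_a - f_{a_0}\|_E^2
\le (\tau/4 + 64\sqrt\tau) \kappa\rho
\le (\tau/2) \kappa\rho.
\]
So the part satisfies \eqref{eq:inv} with $E \setminus H$ and $\tau/2$. This completes the step.

There are at most $2 \log n$ steps, so there are at most $(N+1)^{4\theta\rho \log n} \le 2^{\Lambda\rho/\kappa}$ final classes. Let $a, a'$ lie in one of them. By \eqref{eq:aside}, the points set aside contribute at most
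\[ 16 \tau_0^{-1/4} \kappa\rho \sum_{j \ge 0} 2^{-j/4} \le 101 \tau_0^{-1/4} \kappa\rho = \varepsilon\kappa\rho/2 \]
to $\|f_a - f_{a'}\|_{1,L}$. On the final set $E$, nonnegativity and \eqref{eq:inv} give $\|f_a - f_{a'}\|_E^2 \le 2\tau_0\kappa\rho$. So $E$ contributes at most $2\tau_0\kappa\rho/L = \varepsilon\kappa\rho/2$. \qed
\end{proof}

For each $\rho$, fix one such partition and call its classes the \emph{$\rho$-classes}.

\subsection{From Approximate to Exact Descriptions}

Lemma~\ref{lem:cover} is approximate, and its errors would accumulate if we used it repeatedly. We now remove them. Call a pair $(c, P)$, with $c \subset [N]$ and $P \subset U$, \emph{admissible} if
\begin{itemize} \itemsep=0.5ex
\item every $A_i$ either lies inside $P$ or has at most $0.65\kappa$ points in $P$; and
\item for every $i \in c$, the set $A_i$ lies inside $P$ and has at least $0.85\kappa$ points where $f_c \ge K$.
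\end{itemize}
An index $i$ is \emph{true} if $A_i \subset P$, and \emph{false} otherwise. In the application, $P$ is the neighborhood of a vertex and $c$ indexes the cores through it.

\begin{lemma} \label{lem:exact}
For every $d \ge 1$, there is a collection of at most $2^{4\Lambda d/\kappa}$ subsets of $[N]$ with the following property. For every admissible $(c, P)$ with $|c| \le d$, some member of the collection contains $c$ and consists of true indices.
\end{lemma}

\begin{proof}
An encoder who knows $(c, P)$ sends names of classes to a decoder who knows only $d$ and the sets $A_i$. The collection will be the set of possible outputs of the decoder.

The decoder keeps a set $\nu$ of true indices, initially empty. We describe a \emph{pass} that starts with $|c \setminus \nu| \le \rho$, ends with $|c \setminus \nu| \le \rho/2$, and uses one of at most $2^{2\Lambda\rho/\kappa}$ messages. Running passes with $\rho = d, d/2, d/4, \dotsc$ until $\rho < 1$ proves the lemma.

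Put $a \coloneqq c \setminus \nu$ and $Q \coloneqq \bigcup_{i \in \nu} A_i \subset P$. Outside $Q$ we have $f_c = f_a$. Therefore
\begin{equation} \label{eq:self}
\text{for every $i \in a$, at least $0.85\kappa$ points of $A_i$ lie in $Q \cup \{f_a \ge K\}$.}
\end{equation}
The encoder names the $\rho$-class of $a$. The decoder takes the first member $a'$ of this class that satisfies \eqref{eq:self} with $a'$ in place of $a$.

\emph{Remove the false indices.} For $y \subset [N]$, define $\trim(y)$ as follows. While there is an $i \in y$ such that $A_i$ has fewer than $0.75\kappa$ points in $Q \cup \{f_y \ge L\}$, delete the first such $i$ and update $f_y$. If $y$ is trimmed and $i \in y$ is false, then $A_i$ has at least $0.1\kappa$ points outside $P$ where $f_y \ge L$. Summing over the false indices, we find that
\begin{equation} \label{eq:false}
\#\{\text{false } i \in y\} \le 10 \|g\|_{1,L}/\kappa
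\quad\text{if $y$ is trimmed and $f_y \le g$ outside $P$.}
\end{equation}

Put $y_1 \coloneqq \trim(a')$ and $\rho_j \coloneqq \rho/100^j$. Write $b_j$ for the set of false indices in $y_j$. As $f_a$ vanishes outside $P$, we may apply \eqref{eq:false} with $g = f_{a'} - f_a$. This gives $|b_1| \le \rho_1$.

Suppose that $|b_j| \le \rho_j$ and $\rho_j \ge 1$. The encoder names the $\rho_j$-class of $b_j$. The decoder takes the first member $b'_j$ of this class that is contained in $y_j$, and puts $y_{j+1} \coloneqq \trim(y_j \setminus b'_j)$. Outside $P$ we have $f_{y_j} = f_{b_j}$, and hence $f_{y_{j+1}} \le f_{b_j} - f_{b'_j}$. So \eqref{eq:false} gives $|b_{j+1}| \le \rho_{j+1}$. Once $\rho_j < 1$, the decoder holds a set $y \subset a'$ of true indices. The number of possible messages is at most $2^{\Lambda(\rho + \rho/99)/\kappa}$.

\emph{Bound the losses.} The sets $b'_j$ remove at most $\rho/99$ indices in total. To count those removed by trimming, let $H \coloneqq \{f_{a'} \ge K\}$, so that $|H| \le \kappa\rho/K$. When $i$ is trimmed, \eqref{eq:self} for $a'$ shows that $A_i$ has at least $0.1\kappa$ points of $H$ that lie in fewer than $L$ of the current sets. The deletion lowers this count at each of these points, so a point plays this role fewer than $L$ times. Trimming therefore removes at most $10L|H|/\kappa \le \rho/100$ indices in total. Altogether, $|a' \setminus y| \le 0.021\rho$.

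\emph{Extend.} The decoder now knows the subset $P' \coloneqq Q \cup \bigcup_{i \in y} A_i$ of $P$. It adds to $\nu$ every $i$ with $|A_i \cap P'| > 0.65\kappa$. All these indices are true.

If $i \in a$ is not added, then by \eqref{eq:self} the set $A_i$ has at least $0.2\kappa$ points in $Z \coloneqq \{u \notin P' : f_a(u) \ge K\}$. On $Z$ we have $f_{a'} = f_{a' \setminus y}$. So at each point of $Z$, either $f_a \le 2 f_{a' \setminus y}$ or $f_a - f_{a'} > f_a/2 \ge L$. For the new $\nu$, it follows that
\[
0.2\kappa\, |c \setminus \nu|
\le \sum_{u \in Z} f_a(u)
\le 2\kappa |a' \setminus y| + 2 \|f_a - f_{a'}\|_{1,L}
\le 0.044 \kappa\rho.
\]
Hence $|c \setminus \nu| \le \rho/2$, as required. \qed
\end{proof}

\section{Describe a Web One Vertex at a Time} \label{sec:count}

We now prove $(\diamondsuit)$. We write down the cores on a sample of vertices so sparse that each core has only $\OOO(\log n)$ points in it. We then double the sampling rate repeatedly. Each doubling brings twice as many vertices, but Lemma~\ref{lem:exact} makes each of them half as expensive.

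\begin{proposition} \label{pro:count}
Statement $(\diamondsuit)$ holds if $\beta$ is a large enough absolute constant.
\end{proposition}

\begin{proof}
Consider a web of size $N \le n^2$ in some graph. Let $U_0$ be the union of its cores, and let $d(v)$ be the number of cores containing $v$. Put $k_j \coloneqq 2^{-j} k$. Let $r$ be the largest integer with $k_r \ge \beta_0 \log n$, where $\beta_0$ is a large absolute constant. We claim that there are sets $U_1, \dotsc, U_r \subset U_0$ such that, for all $i \in [N]$ and $1 \le j \le r$,
\begin{itemize} \itemsep=0.5ex
\item[(i)] $|T_i \cap U_j| \le 1.02 k_j$;
\item[(ii)] every $v \notin T_i$ has at most $0.62 k_j$ neighbors in $T_i \cap U_j$;
\item[(iii)] every $v \in C_i$ has at least $0.88 k_j$ partners in $C_i \cap U_j$;
\end{itemize}
and such that
\begin{equation} \label{eq:budget}
\sum_{j=0}^{r-1} \sum_{v \in U_j} \frac{d(v)}{k_j} \le 2rN.
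\end{equation}
Indeed, put each vertex of $U_0$ in $U_j$ independently with probability $2^{-j}$. By the Chernoff bound, each of the $\OOO(n^3 \log n)$ conditions in (i)--(iii) fails with probability $e^{-\Omega(k_j)}$. For large $\beta_0$, they all hold with probability $1 - o(1)$. The left side of \eqref{eq:budget} has mean at most $rN$, so \eqref{eq:budget} holds with probability at least $1/2$. This proves the claim.

\emph{The header.} The description begins with the list of vertices $v \in U_0$. With each of them we give $d(v)$ and the indices $j$ for which $v \in U_j$. We then list the sets $C_i \cap U_r$. By Lemma~\ref{lem:size} and (i), there are $2^{\OOO(N (\log n)^2)}$ possible headers.

\emph{One doubling.} Suppose that, for some $1 \le j \le r$, the decoder knows sets $A_i$ with
\begin{equation} \label{eq:sandwich}
C_i \cap U_j \subset A_i \subset T_i \cap U_j \qquad\text{for all } i.
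\end{equation}
The header provides such sets for $j = r$. By (i) and cleanness, they satisfy \eqref{eq:sets} with $U = U_j$ and $\kappa = 1.02 k_j$. Fix $v \in U_{j-1}$ and put
\[
c \coloneqq \{i : v \in C_i\}, \qquad
P \coloneqq \{u \in U_j : u = v \text{ or $u$ is adjacent to $v$}\}.
\]
If $v \in T_i$, then $A_i \subset P$. If $v \notin T_i$, then (ii) gives $|A_i \cap P| \le 0.62 k_j \le 0.65\kappa$, while (iii) and $C_i \ne \emptyset$ give $|A_i| \ge 0.88 k_j$. So $i$ is true exactly when $v \in T_i$. Moreover, by \eqref{eq:sandwich}, every partner $u \in U_j$ of $v$ has $f_c(u) \ge K$. For $i \in c$, the set $A_i$ contains at least $0.88 k_j \ge 0.85\kappa$ such partners, by (iii). Thus $(c, P)$ is admissible.

By Lemma~\ref{lem:exact}, one of at most $2^{4\Lambda d(v)/\kappa} \le 2^{8\Lambda d(v)/k_{j-1}}$ choices gives the decoder a set $\nu_v$ with
\[ \{i : v \in C_i\} \subset \nu_v \subset \{i : v \in T_i\}. \]
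The sets $\{v \in U_{j-1} : i \in \nu_v\}$ then satisfy \eqref{eq:sandwich} with $j - 1$ in place of $j$.

\emph{The count.} At $j = 0$, the decoder holds sets $B_i$ with $C_i \subset B_i \subset T_i$. It never looks at the graph. Let $\DDD_N$ be the set of its outputs over all graphs and all webs of size $N$. By \eqref{eq:budget}, each header has at most $2^{16\Lambda r N}$ continuations. As $r \le \log n$, we get $\log |\DDD_N| = \OOO(N (\log n)^5)$. \qed
\end{proof}

\begin{remark}
The encoder and decoder appear only in the analysis, so their running time is irrelevant. The pruning algorithm only counts neighbors, intersections, and covered pairs.
\end{remark}

\section{Assembling the Algorithm} \label{sec:wrap}

We can now prove Theorem~\ref{thm:main}. The algorithm is as follows.
\begin{itemize} \itemsep=0.5ex
\item For each set of $\ell$ vertices, list the set consisting of them and their common neighbors. Skip this step if a list is supplied.
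\item Make the list clean as in Section~\ref{sec:clean}.
\item While the list has at least $N_0$ members, apply Proposition~\ref{pro:find} to $N_0$ of them and delete the clique $T$ that it returns.
\end{itemize}

\noindent Since $(\diamondsuit)$ is proved, the conclusions of Lemma~\ref{lem:clean} and Proposition~\ref{pro:safe} hold together with probability $1 - \OOO(1/n)$. Assume that they do.
\begin{itemize} \itemsep=0.5ex
\item By Lemma~\ref{lem:clean}, the first step lists $S$ and the second step keeps it.
\item Whenever the third step deletes $T$, some web of size $N \le N_0 \le n^2$ covers at least $\lambda N$ pairs of $\cut(T)$. By Proposition~\ref{pro:safe}, $T \ne S$.
\item The final list has fewer than $N_0 = \OOO(n^2/k^2)$ members.
\item The first step takes time $n^{\ell + \OOO(1)}$. The others take time polynomial in $n$ and the length of the list.
\end{itemize}
This proves Theorem~\ref{thm:main}.

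For Corollary~\ref{cor:four}, output a member of the final list that contains the four given vertices. These are drawn independently from $S$ after $G$ is fixed, and every other member meets $S$ in at most $\ell$ vertices. So the probability that another member contains all four is at most
\[ N_0 (\ell/k)^4 = \OOO\bigl(n^2 (\log n)^4/k^6\bigr) = o(1). \]

\appendix

\section{The Lower Bounds} \label{app:lower}

Each part of Theorem~\ref{thm:lower} uses a random pair $(S, G)$ in which $S$ is a uniformly random $k$-set and is one of many interchangeable cliques. To realize such a pair in the model, we couple it with $R$ so that the cut edges of $G$ usually lie in $R$. The adversary samples $G$ from its conditional law given $(S, R)$ and outputs it whenever this is legal.

Say that a random set $X \subset S$ is \emph{dominated} if it can be coupled with a uniformly random subset of $S$ that contains it. By Strassen's theorem \cite{Str65}, this holds if and only if $\Pr[X \in \UUU] \le 2^{-k} |\UUU|$ for every upward-closed family $\UUU$ of subsets of $S$. It suffices to place the sets of neighbors in $S$ of the outside vertices inside conditionally independent dominated sets.

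\subsection{Random Cliques: Proof of Part (a)}

Let $N \coloneqq \lfloor 10^{-5} n^2/k^2 \rfloor$. Let $G$ be the union of cliques on independent uniform $k$-sets $S_1, \dotsc, S_N$, and let $S \coloneqq S_1$. This is a random intersection graph; see \cite{GRS25} for clique recovery in such graphs. The $S_i$ are exchangeable given $G$, and they are distinct with probability $1 - o(1)$. So a list of size $m$ contains $S$ with probability at most $m/N + o(1)$. It remains to construct a coupling that succeeds with probability $1 - o(1)$.

Put $p \coloneqq 2k/n$, so that $pk \le 2$. For $i \ge 2$, let $D_i$ contain each vertex independently with probability $p$. Draw $S_i$ uniformly from the $k$-subsets of $D_i$, or of $V$ if $|D_i| < k$. The latter case occurs for some $i$ with probability at most $N e^{-k/4} = o(1)$. Put
\[ P_i \coloneqq D_i \cap S, \qquad \sigma_u \coloneqq \sum_{i \ge 2 :\, u \in P_i} p\, 4^{|P_i|} \quad (u \in S). \]
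We have $\EE \sigma_u \le 4Np^2 (1 + 3p)^k \le 16 \cdot 10^{-5} e^6 < 0.07$. Since $\Pr[|P_i| \ge j] \le 2^j/j!$, with probability $1 - o(1)$ all $|P_i|$ are at most $(\log n)/20$. Then every term of $\sigma_u$ is at most $2n^{-0.4}$. The Chernoff bound for the truncated terms shows that, with probability $1 - o(1)$, we have $\sigma_u \le 1/2$ for all $u$. Fix $S$ and such sets $P_i$.

For $w \notin S$, let $W$ be the union of those $P_i$ with $w \in D_i$. It contains the neighbors of $w$ in $S$ whenever all $|D_i| \ge k$, and these unions are independent for different $w$. Form $X$ by adding each vertex of $S$ to $W$ independently with probability $1/4$. Then
\[
\Pr[X = Y] = (3/4)^{k - |Y|}\, 4^{-|Y|} \EE\bigl[ 1\{W \subset Y\}\, 4^{|W|} \bigr].
\]
Fix $u \in S \setminus Y$. Write $W = W_0 \cup W_1$, where $W_1$ comes from the $P_i$ that contain $u$ and $W_0$ from the others. These two sets are independent. The event $W \subset Y$ means that $W_0 \subset Y$ and $W_1 = \emptyset$, while $W \subset Y \cup \{u\}$ implies $W_0 \subset Y$. Hence
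\[
\frac{\Pr[X = Y \cup \{u\}]}{\Pr[X = Y]}
\le \frac13 \prod_{i :\, u \in P_i} \frac{1 - p + p\, 4^{|P_i|}}{1 - p}
\le \frac{e^{2\sigma_u}}3 < 1.
\]
So each vertex belongs to $X$ with conditional probability at most $1/2$, whatever the status of the others. Revealing the vertices one by one shows that $X$ is dominated. \qed

\subsection{Symplectic Graphs: Proof of Part (b)}

Take a prime $q$ with $1000k \le q \le 2000k$, and equip $\mathbb F_q^{2r}$ with a nondegenerate alternating form. A \emph{Lagrangian} is a subspace $M$ with $M = M^\perp$. Each has dimension $r$, and their number is $J = \prod_{i=1}^r (q^i + 1) \ge q^{r(r+1)/2}$.

Choose a uniformly random set of $kq^r \le n$ \emph{active} vertices and a uniformly random Lagrangian $M$. Give the active vertices independent uniform labels $x_v \in \mathbb F_q^{2r}$, conditioned on exactly $k$ labels lying in $M$. This asks a binomial variable with mean $k$ to equal $k$, so the condition has probability $\pi = \Omega(k^{-1/2})$. Let $S$ be the set of those $k$ vertices. Join two active vertices if their labels are orthogonal, and leave the other vertices without edges. Then $S$ is a clique.

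The labels of $S$ span $M$ except with probability at most $q^{r-k} = o(1)$. For fixed labels, each member of a list spans at most one Lagrangian. So, without the conditioning, a list of size $m$ has a member that spans $M$ with probability at most $m/J$. With the conditioning, the list therefore contains $S$ with probability at most $m/(J\pi) + o(1)$. Note that $J\pi = \Omega(k^{(r^2 + r - 1)/2})$.

It remains to couple. For an active $w \notin S$, let $X$ be its set of neighbors in $S$. Given $M$, $S$, and the labels of $S$, these sets are independent and identically distributed. Since $x_w \notin M^\perp$, the label $x_w$ is orthogonal to exactly a $1/q$ fraction of $M$. Averaging over the labels of $S$ as well,
\[
\EE\bigl[ 2^{|X|}\, 1\{X \ne \emptyset\} \bigr] = (1 + 1/q)^k - (1 - 1/q)^k \le 0.003.
\]
By Markov's inequality, with probability at least $0.997$ the conditional law of $X$ satisfies $\sum_{Y \ne \emptyset} 2^{|Y|} \Pr[X = Y] \le 1$. In that case, every nonempty upward-closed family $\UUU$ with $\emptyset \notin \UUU$ has
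\[ \Pr[X \in \UUU] \le \max_{Y \in \UUU} 2^{-|Y|} \le 2^{-k} |\UUU|. \]
The other upward-closed families are trivial, so $X$ is dominated. Against the resulting adversary, a list of size $m$ succeeds with probability at most $m/(J\pi) + 0.003 + o(1)$. This proves the bound. For $k = n^{o(1)}$, the largest allowed $r$ is $(1 - o(1)) \log n/\log k$. \qed

\begin{thebibliography}{BBKS24}

\bibitem[AKS98]{AKS98}
N. Alon, M. Krivelevich, and B. Sudakov.
Finding a large hidden clique in a random graph.
\emph{Random Structures \& Algorithms} 13, 1998.

\bibitem[BBKS24]{BBKS24}
J. B{\l}asiok, R.-D. Buhai, P. K. Kothari, and D. Steurer.
Semirandom planted clique and the restricted isometry property.
FOCS 2024. arXiv:2404.14159.

\bibitem[BKS23]{BKS23}
R.-D. Buhai, P. K. Kothari, and D. Steurer.
Algorithms approaching the threshold for semi-random planted clique.
STOC 2023. arXiv:2212.05619.

\bibitem[BMS18]{BMS18}
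J. Balogh, R. Morris, and W. Samotij.
The method of hypergraph containers.
ICM 2018. arXiv:1801.04584.

\bibitem[CSV17]{CSV17}
M. Charikar, J. Steinhardt, and G. Valiant.
Learning from untrusted data.
STOC 2017.

\bibitem[FK01]{FK01}
U. Feige and J. Kilian.
Heuristics for semirandom graph problems.
\emph{Journal of Computer and System Sciences} 63, 2001.

\bibitem[GRS25]{GRS25}
A. G\"obel, J. Ruff, and L. Schiller.
Robust algorithms for finding cliques in random intersection graphs via sum-of-squares.
arXiv:2511.20376, 2025.

\bibitem[GW25]{GW25}
V. Guruswami and H.-P. Wang.
Semirandom planted clique via 1-norm isometry property.
IPCO 2025. arXiv:2506.17916.

\bibitem[KW82]{KW82}
D. J. Kleitman and K. J. Winston.
On the number of graphs without 4-cycles.
\emph{Discrete Mathematics} 41, 1982.

\bibitem[MMT20]{MMT20}
T. McKenzie, H. Mehta, and L. Trevisan.
A new algorithm for the robust semi-random independent set problem.
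SODA 2020.

\bibitem[RV08]{RV08}
M. Rudelson and R. Vershynin.
On sparse reconstruction from Fourier and Gaussian measurements.
\emph{Communications on Pure and Applied Mathematics} 61, 2008.

\bibitem[SS96]{SS96}
M. Sipser and D. A. Spielman.
Expander codes.
\emph{IEEE Transactions on Information Theory} 42, 1996.

\bibitem[Ste17]{Ste17}
J. Steinhardt.
Does robustness imply tractability? A lower bound for planted clique in the semi-random model.
arXiv:1704.05120, 2017.

\bibitem[Str65]{Str65}
V. Strassen.
The existence of probability measures with given marginals.
\emph{Annals of Mathematical Statistics} 36, 1965.

\end{thebibliography}

\end{document}
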